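# Soliton resolution for the radial energy-critical Schrödinger equation in three dimensions under an explicit amplitude bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider radial solutions, bounded in $\dot H^1(\mathbb R^3)$, of $iu_t+\Delta u+|x|^{-b}|u|^{4-2b}u=0$ with $0\le b<3/2$. This includes the quintic NLS. We prove that such a solution decomposes, continuously in time, into ground states and a free wave if and only if its scale-invariant amplitude is asymptotically below an explicit constant. This constant is strictly larger than the amplitude of the ground state. For the quintic NLS we deduce that the ground state is the only profile of small type II solutions. For a saturated energy-critical nonlinearity we obtain soliton resolution for all bounded radial solutions. The main step is a Liouville theorem for nonradiative solutions.

## 1. Introduction

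We study
$$iu_t+\Delta u+|x|^{-b}|u|^\alpha u=0,\qquad x\in\mathbb R^3,\quad 0\le b<\tfrac32,\quad \alpha=4-2b. \tag{1.1}$$
The ground state is $Q=(1+|x|^{2-b}/(3-b))^{-1/(2-b)}$. For $b=0$ we also call it $W$.

A *bounded solution* is a radial solution $u\in C([0,T);\dot H^1)$, $T\le\infty$, with conserved energy and $\sup_t\|\nabla u(t)\|_2<\infty$. Put $\tau(t)=t$ if $T=\infty$, and $\tau(t)=T-t$ otherwise. We say that $u$ *resolves* if there are $u_+\in\dot H^1$, an integer $J\ge0$, phases $\theta_j(t)$ and scales $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll\sqrt{\tau(t)}$ such that
$$\lim_{t\to T}\Big\|u(t)-e^{it\Delta}u_+-\sum_{j=1}^Je^{i\theta_j(t)}\lambda_j(t)^{-1/2}Q\big(\cdot/\lambda_j(t)\big)\Big\|_{\dot H^1}=0 .$$
The radial soliton resolution conjecture says that every bounded solution resolves.

### Previous results

Scattering below the ground state is due to Kenig and Merle [KM] for $b=0$ and radial data, and to Su and Zhao [SZ] without symmetry. For $0<b<3/2$ it is proved in Park [P]; see also [GX] and the references there. Solutions at the energy of $Q$ were classified by Duyckaerts and Merle [DM] for $b=0$, and in [LYZ, Th] for $0<b<1/2$ and $b=1$.

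For $b=0$ and energy slightly above $E(W)$, Nakanishi and Roy [NR] proved that a radial solution either scatters, or leaves the ground states and blows up (if it lies in $L^2$), or remains near the ground states. They left the asymptotics in the last case open. Special solutions with one bubble were constructed in [OP, Sc].

Soliton resolution is known for the radial energy-critical wave equation [DKM2, JL]. For non-integrable Schrödinger equations it is known for the equivariant self-dual Chern–Simons–Schrödinger equation [KKO]. For NLS, the general results give a free wave plus a weakly bound part that is not identified; see [T] and the discussion in [HJW].

### New results

Define the asymptotic amplitude
$$\mathfrak a(u)=\limsup_{t\to T}\ \sup_{|x|\le\sqrt{\tau(t)}}|x|^{1/2}|u(t,x)| .$$
It is finite, since $4\pi|x||u|^2\le\|\nabla u\|_2^2$ for radial $u$. The ground state satisfies $\sup(|x|^{1/2}Q)^\alpha=(2+\alpha)/8$.

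**Theorem 1.** *A bounded solution of (1.1) resolves if and only if*
$$\mathfrak a(u)^\alpha<V_\alpha:=\frac{24(2+\alpha)}{3(2+\alpha)^2+4\alpha^2}.$$

The ratio of $V_\alpha$ to the ground state value is $48/43$ for $b=0$ and $3$ for $b=1$. There is no restriction on the energy, the number of bubbles or the size of the radiation.

In particular, $u$ resolves whenever $\limsup\|\nabla u\|_2^2<4\pi V_\alpha^{2/\alpha}$. For $b=1$ this reads
$$\limsup_{t\to T}\|\nabla u(t)\|_2^2<\tfrac94\|\nabla Q\|_2^2,$$
and for $b$ near $3/2$ the factor exceeds $23$. The scattering theory corresponds to the factor $1$.

**Theorem 2.** *Let $b=0$. There is $\eta>0$ such that a bounded solution resolves, with $J\le1$, in each of the following cases:*

1. $\limsup_{t\to T}\int_{|x|\le\sqrt{\tau(t)}}|\nabla u|^2\le\|\nabla W\|_2^2+\eta$;
2. $T=\infty$ *and* $E(u)<E(W)+\eta$.

Case 1 is the Schrödinger analogue of [DKM1]. It covers all solutions that remain near the ground states, so it gives the asymptotics in the case left open in [NR].

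**Theorem 3.** *Let $0\le b<3/2$. Every bounded solution of the energy-critical equation*
$$iu_t+\Delta u+\frac{|x|^{-b}|u|^\alpha u}{1+|x|^{2-b}|u|^\alpha}=0 \tag{1.2}$$
*resolves, with $Q$ replaced by the positive radial stationary solution of (1.2).*

We do not prove the full conjecture for (1.1). It remains to exclude bounded solutions with $\mathfrak a(u)^\alpha\ge V_\alpha$. We also do not claim that $J\ge2$ occurs.

### Method

Reducing asymptotic questions to a Liouville theorem follows Martel and Merle [MM] and Duyckaerts, Kenig and Merle [DKM2]. The new ingredient is the rigidity mechanism.

Let $[u]_\pm$ be the $\dot H^{1/2}_tL^2_x$ norms of the parts of $u$ with positive and negative *time* frequency. Scale invariance formally gives $[u]_+=[u]_-$. If $u$ does not radiate, a Carleman inequality bounds its positive frequencies by those of the nonlinearity. Extending $u$ harmonically in time and applying the chain rule for $\bar\partial$ then gives $[u]_+\le c[u]_-$ with $c<1$. So $u$ is stationary.

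These norms are not known to be finite a priori. Sections 3–6 prove a localized version of the argument, and Sections 7–8 deduce the theorems.

## 2. Setting and the Liouville theorem

Put $r=|x|$, $\phi=ru$ and $v=r^{-1/2}\phi$. Both equations become
$$i\phi_t+\phi_{rr}+F=0,\qquad F=r^{-2}G,\qquad G=G(r,\phi)=r^{1/2}N(v), \tag{2.1}$$
where $N(z)=|z|^\alpha z$ or $N(z)=|z|^\alpha z/(1+|z|^\alpha)$. Here $1<\alpha\le4$ and $|DN(z)|\lesssim|z|^\alpha$. Also $N=\nabla\mathcal N$ for a radial function $\mathcal N$ with $\mathcal N(0)=0$. We have $\bar\phi F\ge0$ and
$$2r\operatorname{Re}(F\bar\phi_r)=\bar\phi F+2\partial_r\mathcal N(v),\qquad r|F|+r^2|F_r|\lesssim|v|^\alpha(|\phi_r|+|\phi|/r). \tag{2.2}$$

Let $\mathcal H=\{f:f(0)=0,\ f'\in L^2(0,\infty)\}$, with norm $\|f\|_{\mathcal H}=\|f'\|_2$. In the variable $\log r$, the map $f\mapsto r^{-1/2}f$ identifies $\mathcal H$ with $H^1(\mathbb R)$. We write
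$$|f|_*=\sup r^{-1/2}|f|\le\|f\|_{\mathcal H},\qquad f^{(\lambda)}(r)=\lambda^{-1/2}f(\lambda r),\qquad \phi^{(\lambda)}(t)=\phi(\lambda^2t)^{(\lambda)} .$$
Up to the factor $4\pi$, the energy is $\frac12\|\phi\|_{\mathcal H}^2-\int\mathcal N(v)\,dr/r$.

Let $S(t)=e^{it\partial_r^2}$, acting on odd extensions. Let $\mathcal D$ be the space of odd functions whose Fourier transform lies in $C_c^\infty(\mathbb R\setminus0)$. Fix a smooth nonincreasing $\zeta$, equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $\zeta_R=\zeta(\cdot/R)$.

A *weak solution* is a weakly continuous distributional solution $\phi\in L^\infty(I;\mathcal H)$ of (2.1).

**Lemma 2.1.** *Weak solutions have the following properties, with constants depending on their bound in $\mathcal H$.*

(a) $\|\phi(t)-\phi(t')\|_2\lesssim|t-t'|^{1/2}$ *and* $\|\phi(t)-\phi(t')\|_\infty\lesssim|t-t'|^{1/4}$. *A bounded sequence has a subsequence converging to a weak solution, locally uniformly and weakly in $\mathcal H$ at each time.*

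(b) *If $\phi(t_0)=0$, then $\phi\equiv0$.*

(c) *For $\varphi\in\mathcal D$,* $\big|\frac d{dt}\langle\phi(t),S(t)\varphi\rangle_{L^2}\big|\lesssim_\varphi\langle t\rangle^{-2}$.

(d) *The nonzero stationary solutions are $e^{i\theta}q^{(\lambda)}$, where $q=rQ$.*

*Proof.* By Hardy's inequality $\phi_t\in L^\infty\mathcal H^*$. Interpolation and Arzelà–Ascoli give (a). If $\phi(t_0)=0$, then $\phi\in L^\infty_{\rm loc}H^1_0$ by (a). Its mass is then conserved, which gives (b).

The derivative in (c) is $i\langle F,S(t)\varphi\rangle$. For some $c>0$, the function $S(t)\varphi$ is $O(r|t|^{-M})$ on $r\le c|t|$ for every $M$. On $r\gtrsim|t|$, write $\varphi$ as the derivative of a Schwartz function, integrate by parts once, and use (2.2).

For (d), let $s=\log r$. Then $v_{ss}=v/4-N(v)$, so $\operatorname{Im}\bar vv_s=0$ and $|v_s|^2=|v|^2/4-2\mathcal N(v)$. Hence a nonzero $v$ has constant phase and is a translate of the unique positive homoclinic orbit. ∎

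A weak solution on $\mathbb R$ is *nonradiative* if $S(-t)\phi(t)\rightharpoonup0$ as $t\to\pm\infty$. This class is invariant under scaling and time translation. By (c), it is closed under the limits in (a).

Call $a>0$ *admissible* if there are $\vartheta\in(0,1)$ and $0<\gamma<\sqrt7$ such that
$$\frac{|N_z-2|^2}{\vartheta}+\frac{|N_{\bar z}|^2}{1-\vartheta}\le\gamma^2\qquad\text{for }|z|\le a. \tag{2.3}$$
By Cauchy–Schwarz, $N(z)-2z$ is then $\gamma$-Lipschitz on this disc.

For the pure power, put $V=|z|^\alpha$. Then $N_z=(1+\frac\alpha2)V$ and $|N_{\bar z}|=\frac\alpha2V$. With $\vartheta=4/7$, the left side of (2.3) is convex in $V$, equals $7$ at $V=0$, and is less than $7$ for $0<V<V_\alpha$. Increasing $\vartheta$ slightly shows that **$a$ is admissible whenever $a^\alpha<V_\alpha$.**

For (1.2) we have $0\le N_z\le2$ and $|N_{\bar z}|\le4/3$. So **every $a$ is admissible**, with $\vartheta=2/3$ and $\gamma^2=6$.

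**Theorem 4 (Liouville theorem).** *If $a$ is admissible, then every nonradiative solution with $|v|\le a$ is stationary.*

In Sections 3–6 we fix an admissible $a$. All solutions there are nonradiative and satisfy $|v|\le a$.

## 3. Regularity of nonradiative solutions

Write $\hat f(\omega)=(2\pi)^{-1/2}\int e^{i\omega t}f\,dt$, so that $D=i\partial_t$ has symbol $\omega$. Let $D_\pm=\max(\pm D,0)$. For dyadic $k$, let $P_k^\pm$ be the Littlewood–Paley projection to $\pm\omega\sim k^2$. Put $\mathsf V_\rho=\sin(\rho\sqrt D)/\sqrt D$.

If $0\le\rho\le r'$ and $kr'\ge1$, the kernel $\mathsf K$ of $\mathsf V_\rho P_k^+$ satisfies
$$\int|\mathsf K(t)|\langle t/r'^2\rangle^M\,dt\lesssim_M(r'/k)^{1/2}. \tag{3.1}$$
Indeed, each derivative of the symbol costs $O(r'/k)$. So $\|\langle kt/r'\rangle^{M+1}\mathsf K\|_2\lesssim1$ by Plancherel, and Cauchy–Schwarz gives (3.1).

Let $z=\phi(\cdot+h)-\phi$ and $H=G(\cdot+h)-G$ be time increments. Both are bounded. We claim that
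$$P_k^+z(t,r)=-\int_r^\infty\mathsf V_{r'-r}P_k^+H(t,r')\,\frac{dr'}{r'^2}. \tag{3.2}$$
To see this, take $\hat\eta\in C_c^\infty(0,\infty)$ and the free wave $\Theta(t,r')=\mathsf V_{r'-r}\eta(t)$. It satisfies $\Theta=0$ and $\Theta_{r'}=\eta$ at $r'=r$. Hence
$$\frac d{dt}\int_r^\infty i\phi\bar\Theta\,dr'=-\phi(t,r)\bar\eta(t)-\int_r^\infty F\bar\Theta\,dr'.$$
Let $\varphi_\pm\in\mathcal D$ have the same spatial Fourier transform as $\Theta(0)$ on $\pm\xi>0$. By nonstationary phase, $1_{r'>r}\Theta(t)-S(t)\varphi_\pm\to0$ in $L^1((0,\infty),\langle r'\rangle dr')$ as $t\to\pm\infty$. Since $\phi$ is nonradiative, the boundary terms at $t=\pm\infty$ vanish. Integrating in $t$ and taking increments gives (3.2), which converges absolutely by (3.1).

Let $B_R=(-R^2,R^2)\times(0,R)$. We consider solutions of the form
$$\phi=\ell+\epsilon w,\qquad\ell\in\mathbb C,\quad|\ell|^2\le\epsilon,\qquad\|w\|_{L^2(B_R)}\le C_0R^{1+p}\quad(R\ge1), \tag{3.3}$$
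with $0\le p\le3/2$. Put
$$Y=G/\epsilon,\qquad g(r)=\epsilon^{-1}|\ell|\min(1,|\ell|r^{-1/2})^\alpha,\qquad\varrho=1+r+|t|^{1/2},\qquad m=r^{-3/2}\varrho^{1+p}.$$
Then $r^2(iw_t+w_{rr})=-Y$, and
$$|Y-2w|\le\gamma|w|+Cg,\qquad g\le r^{-1/2},\qquad\|g\|_2\lesssim|\ell|^2/\epsilon. \tag{3.4}$$
For the first bound, compare $G(r,\phi)$ with $G(r,\ell)$ where $|\ell|\le a\sqrt r$. Elsewhere use $|\phi|\le|\ell|$. The last bound uses $\alpha>1$.

**Lemma 3.1.** *Under (3.3),*
$$|w|+r|w_r|+r^2|w_{rr}|+r^2|w_t|\lesssim m .$$
*Over a time step $|h|\le r^2$, the increments of $r^2w_t$ and $rw_r$ are $O((|h|/r^2)^{1/4}m)$ and $O((|h|/r^2)^{1/2}m)$ respectively.*

*Suppose a sequence satisfies (3.3) with fixed $C_0,p$ and with $\epsilon_n\to0$. Then along a subsequence $w_n\to w^0$, together with the derivatives above, locally uniformly in $r>0$. Moreover $iw^0_t+w^0_{rr}=0$ and $D_+w^0=0$.*

*Proof.* Let $z=(w(\cdot+h)-w)/h$ with $0<h<1$. Let $\mu=r^{-2}m+\delta$ with $\delta>0$, and $X=\sup|z|/\mu<\infty$. We have $r^2|iz_t+z_{rr}|\lesssim|z|$, and
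$$\mu(t',r')\lesssim\mu(t,r)\langle(t-t')/r'^2\rangle^2\qquad\text{for }r'\ge r/2.$$
For $kr\ge1$ we get
$$|P_k^\pm z(t,r)|\lesssim(kr)^{-1/2}X\mu(t,r). \tag{3.5}$$
For the sign $+$, use (3.1) and (3.2). For the sign $-$, the operator is $\partial_r^2-|D|$. Use its Green function $e^{-|r-r'||D|^{1/2}}/(2|D|^{1/2})$, cut off to $r/2<r'<2r$. At frequency $k^2$ its time kernel has weighted $L^1$ norm $O(k^{-1}e^{-ck|r-r'|})$. This gives the better factor $(kr)^{-2}$.

Let $f$ be the part of $z$ with $k\le K/r$, evaluated at time $t$ and viewed on $(r/2,r)$. Moving the difference quotient onto the kernel and using (3.3) gives $r^{-1/2}\|f\|_2\lesssim_K\mu$. The equation gives $r^2\|f''\|_\infty\lesssim_KX\mu$. By Gagliardo–Nirenberg and (3.5),
$$X\le C_K(1+X^{1/5})+CK^{-1/2}X .$$
Taking $K$ large gives $X\lesssim1$, uniformly in $h$ and $\delta$. This bounds $w_t$, and (3.5) gives its Hölder bound.

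It follows that $\|w(t)\|_{L^2(r/2,r)}\lesssim r^{1/2}m$ for each $t$. The equation and (3.4) then bound $w$, $w_r$ and $w_{rr}$. The Hölder bound for $w_r$ follows by interpolation. Also, (3.2) now holds with $(z,H)=(w_t,Y_t)$.

These bounds give the compactness. We have $v_n\to0$ and $|Y_n|\lesssim r^{-\alpha/2}|\phi_n|^{1+\alpha}/\epsilon_n\to0$, locally uniformly in $r>0$. So $w^0$ solves the free equation. Since $|Y_t|\lesssim|v|^\alpha|w_t|$, dominated convergence in (3.2) gives $P_k^+Dw^0=0$ for all $k$. We may sum over $k$, because $\int\langle t\rangle^{-2}\|w^0(t)\|_{L^2(0,R)}dt<\infty$ for every $R$. ∎

We will use the formulas
$$|D|f(t)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(t)-f(t')}{(t-t')^2}dt',\qquad\tfrac12|D||f|^2=\operatorname{Re}(\bar f|D|f)-\Gamma(f), \tag{3.6}$$
where
$$\Gamma(f)(t)=\frac1{2\pi}\int\frac{|f(t)-f(t')|^2}{(t-t')^2}\,dt'.$$

## 4. A power gain at large scales

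The amplitude bound gives $\|\phi\|_{L^2(B_R)}\lesssim R^2$. Local conservation of mass improves this.

**Lemma 4.1.** *There is $\theta>0$ such that $\|\phi\|_{L^2(B_R)}\lesssim R^{2-\theta}$ for $R\ge1$.*

*Proof.* Assume $\phi\ne0$. All scales are dyadic. Put
$$A(R)=\sup_{K\ge1}K^{-1/8}(KR)^{-2}\|\phi\|_{L^2(B_{KR})},\qquad\text{so that } A(KR)\le K^{1/8}A(R).$$
Every limit of $\phi^{(R)}$ as $R\to\infty$ vanishes at $t=0$, hence identically. So $A(R)\to0$. Lemma 3.1 applies to $\phi^{(R)}$ with $\ell=0$, $\epsilon=A(R)$ and $p=9/8$.

The local mass $M_R=\int\zeta_R|\phi|^2dr$ satisfies $M_R'=2\int\zeta_R'\operatorname{Im}\bar\phi\phi_r$. So for $|t|\le R^2$,
$$M_R(t)\lesssim R^2A(R)^2,\qquad|M_R(t)+M_R(-t)-2M_R(0)|\lesssim A(R)^2|t|^{3/2}/R. \tag{4.1}$$

Let $1\ll R_0<R$ and $I=\{R_0^2<|t|<R^2\}$. Put $\mathcal T=\pi^{-1}\int_I(\phi(0)-\phi(t))t^{-2}dt$. Expanding the square and using (4.1),
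$$X:=\frac1{2\pi}\int_I\int\zeta_R\frac{|\phi(t)-\phi(0)|^2}{t^2}\,dr\,dt=\operatorname{Re}\int\zeta_R\overline{\phi(0)}\,\mathcal T\,dr+O(A(R)^2).$$
By (4.1), $\|\mathcal T\|_{L^2(0,2R_0)}\lesssim A(R_0)/R_0$. For $R_0\le L\le R$ we have
$$\|\mathcal T-\phi_{rr}(0)\|_{L^2(L,2L)}\lesssim\big(\eta+(R_0/L)^{1/2}\big)\frac{A(L)}L+\frac{A(R)}R,$$
where $\eta\to0$ as $R_0\to\infty$. The second and third terms bound the contributions of $|t|<R_0^2$ and $|t|>R^2$ to $|D|\phi(0)$. They come from the Hölder bound and from (4.1). The first term bounds $|D|\phi(0)-\phi_{rr}(0)$. It comes from the compactness in Lemma 3.1, since every limit satisfies $|D|w^0=-iw^0_t=w^0_{rr}$.

Write $\zeta_R=\zeta_{R_0}+(\zeta_R-\zeta_{R_0})$ and integrate by parts in the second piece. With $\Sigma=\sum_{R_0\le L\le R}A(L)^2$, we obtain
$$X+\int_{2R_0}^R|\phi_r(0)|^2dr\lesssim A(R_0)^2+A(R)^2+\eta\Sigma .$$
On the other hand, writing $\phi(t)=\phi(0)+(\phi(t)-\phi(0))$ and using Hardy's inequality and (4.1),
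$$\Sigma\lesssim A(R)^2+\sum_{R_0\le L\le R}L^{-4}\|\phi\|_{L^2(B_L)}^2\lesssim A(R_0)^2+A(R)^2+X+\int_{2R_0}^R|\phi_r(0)|^2dr .$$
Absorb $\eta\Sigma$ and let $R\to\infty$. This gives $\sum_{L\ge R_0}A(L)^2\le CA(R_0)^2$ for all large $R_0$. So these tail sums decay geometrically. ∎

## 5. The main estimate

**Lemma 5.1.** *Let $\omega\ge0$, and let $f\in L^2(0,\infty)\cap H^2_{\rm loc}(0,\infty)$ have bounded support. Then*
$$\|r^2(f''+\omega f)+2f\|_2\ge\sqrt7\,\|f\|_2 .$$

*Proof.* We may assume the left side is finite. Then $r^2f''\in L^2$, and $rf'\in L^2$ by interpolation on dyadic intervals. Cutting off near $0$ and mollifying, we reduce to $f\in C_c^\infty(0,\infty)$.

Put $z(s)=e^{s/2}f(e^s)$ and $\mathsf S=\partial_s^2+\frac{11}4+\omega e^{2s}$. The left side equals $\|\mathsf Sz-2z'\|_2$. We have
$$\operatorname{Re}\langle\mathsf Sz,z'\rangle=-\omega\|e^sz\|^2,\qquad\|z'\|^2=-\langle\mathsf Sz,z\rangle+\tfrac{11}4\|z\|^2+\omega\|e^sz\|^2.$$
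Hence
$$\|\mathsf Sz-2z'\|^2=\|(\mathsf S-2)z\|^2+7\|z\|^2+8\omega\|e^sz\|^2.\qquad∎$$

For a real $\chi\in C_c^\infty(\mathbb R)$, write
$$U=\chi(t)\zeta(r)w,\qquad[U]_\pm^2=\int_{\pm\omega>0}|\omega|\,\|\hat U(\omega)\|_{L^2_r}^2\,d\omega .$$
These norms are finite for each solution, since $\chi\zeta\phi\in L^2_tH^1_0\cap H^1_tH^{-1}$.

**Proposition 5.2.** *Let $\phi_n=\ell_n+\epsilon_nw_n$ satisfy (3.3) with fixed $C_0$ and $p\in(\frac12,1)$, and let $\epsilon_n\to0$. Fix $\chi$ equal to $1$ on $[-1,1]$. Along a subsequence:*

(a) $\displaystyle\lim_{K\to\infty}\lim_{n\to\infty}\int_{|\omega|>K}|\omega|\,\|\hat U_n\|_2^2\,d\omega=0$;

(b) *if $|\ell_n|^2=o(\epsilon_n)$, then $w_n$ converges in $L^2(B_1)$ to a constant.*

*Proof.* Take $w^0$ from Lemma 3.1. We usually omit the index $n$, and constants do not depend on it. Steps 1–5 hold for every real $\chi\in C_c^\infty(\mathbb R)$.

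**Step 1. An identity combining scaling and mass.** Put $P[f]=\operatorname{Re}(if_t\bar f)$. By (3.6),
$$\mathcal I[f]:=2r\operatorname{Re}(if_t\bar f_r)-P[f]-\tfrac12|D||f|^2=2r\operatorname{Re}(if_t\bar f_r)+\Gamma(f)-2\operatorname{Re}(\bar fD_+f). \tag{5.1}$$
Let $\mathcal B[f]$ be the limit of $\iint\chi^2(\zeta_R-\zeta_\delta)\mathcal I[f]\,dt\,dr$ as $\delta\to0$ and $R\to\infty$. We claim that $\mathcal B[\phi]=0$.

By (2.1) and (2.2),
$$\mathcal I[\phi]=\partial_r\Omega-\tfrac12|D||\phi|^2,\qquad\Omega=\operatorname{Re}\bar\phi\phi_r-r|\phi_r|^2-2\mathcal N(v).$$
The first term contributes nothing, because $\sup_t\int|\Omega|\,dr/r<\infty$. For the second, the cutoff $\zeta_\delta$ contributes $O(\delta^2)$. The function $|D|\chi^2$ has mean zero and is $O(\langle t\rangle^{-2})$, so it remains to consider
$$\int(|D|\chi^2)\,(M_R(t)-M_R(0))\,dt.$$
For $|t|\le R^2$, Lemma 3.1 gives $|M_R'|\lesssim R^{2p-2}$. For $|t|\ge R^2$, use (3.3). The integral is $O(R^{2p-2}\log R)$, which proves the claim.

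The second form of (5.1) now gives
$$\mathcal B[w]=\frac2\epsilon\operatorname{Re}\ \bar\ell\iint\chi^2D_+w\,dt\,dr. \tag{5.2}$$

**Step 2. The right side of (5.2).** Put $\beta=\epsilon^{-1}|\ell||v|^\alpha$. Considering $r\le|\ell|^2$ and $r\ge|\ell|^2$ separately, we find
$$\beta\lesssim g+\min(1,|\ell|r^{-1/2})|w| .$$
So $\|\beta\|_{L^2(B_R)}\lesssim R^{1+p}$, and $\beta/m\to0$ uniformly on $r\ge\delta$ for each $\delta>0$. Define
$$\mathcal L=\int_0^1\!\!\iint\varrho(t,r)^{-4}\big(\beta(t,r)+\beta(t',r)\big)|w(t,r)-w(t',r)|\,dr\,dt\,dt'.$$
The region $\varrho\sim R$ contributes $O(R^{2p-2})$, so $\mathcal L\lesssim1$. We claim that
$$|\mathcal B[w]|\lesssim\mathcal L+o(1). \tag{5.3}$$

Insert (3.2) for $w_t$ into (5.2) and exchange the two radial integrals. This gives
$$|\mathcal B[w]|\lesssim\frac{|\ell|}\epsilon\sum_k\int_0^\infty\frac1r\sup_{0\le\rho\le r}\Big|\int\chi^2\,\mathsf V_\rho P_k^+DY(t,r)\,dt\Big|\,dr .$$
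Let $R_k=\max(1,1/k)$. For $r\ge R_k$, use (3.1) and $\epsilon^{-1}|\ell||Y_t|\lesssim\beta|w_t|$. The integrand, with its prefactor, is $o(1)(kr)^{-1/2}r^{2p-3}$. This part contributes $o(1)$.

For $r\le R_k$, move the multipliers onto $\chi^2$. The function $D\mathsf V_\rho P_k^+\chi^2$ has mean zero and is
$$O\big(r\langle k\rangle^{-1}R_k^{-4}\langle t/R_k^2\rangle^{-3}\big).$$
These bounds sum, over $k$ with $R_k\ge r$, to $O(r\varrho^{-4})$. By the mean zero property we may replace $Y(t)$ by $Y(t)-Y(t')$ and average over $t'\in(0,1)$. Since
$$\epsilon^{-1}|\ell||Y(t)-Y(t')|\lesssim(\beta(t)+\beta(t'))|w(t)-w(t')|,$$
this part is $O(\mathcal L)$.

**Step 3. The two frequency signs balance.** For $j=\operatorname{Im}\bar ww_r$ we have $2\operatorname{Re}(iw_t\bar w_r)=\partial_rP[w]+\partial_tj$. Also $\iint\chi^2\zeta^2P[w]=[U]_+^2-[U]_-^2$. Use the first form of (5.1) against the weight $\zeta^2$ and integrate by parts:
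$$\mathcal B[w]=2\big([U]_-^2-[U]_+^2\big)+\mathcal R[w], \tag{5.4}$$
$$\mathcal R[w]=\iint\chi^2\Big((1-\zeta^2)\mathcal I[w]-r(\zeta^2)'P[w]\Big)-\frac12\iint(|D|\chi^2)\zeta^2|w|^2-\int\zeta^2r\,\mathfrak j\,dr .$$
Here $\mathfrak j(r)=\int(\chi^2)'j\,dt$. There is no boundary term at $r=0$, because $[U]_\pm<\infty$.

The first two terms of $\mathcal R$ are bounded, with uniformly small tails. Indeed, write the nonlocal terms using (3.6). By Lemma 3.1 and (3.3), the region $r+|t|^{1/2}+|t'|^{1/2}\sim R\gg1$ contributes $O(R^{2p-2})$.

For the last term, the equation and $\operatorname{Im}\bar\phi Y=0$ give
$$\mathfrak j'=\frac12\int(\chi^2)''|w|^2dt+\frac1{\epsilon r^2}\operatorname{Im}\ \bar\ell\int(\chi^2)'Y\,dt .$$
Integrate inward from $r=1$, and use that $(\chi^2)'$ has mean zero. This yields
$$\int_0^\delta r|\mathfrak j|\,dr\lesssim\delta^2+\mathcal L\qquad(0<\delta\le1). \tag{5.5}$$
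Thus $\mathcal R[w]=O(1)$. By (5.3) and (5.4),
$$[U]_-^2-[U]_+^2=O(1). \tag{5.6}$$

**Step 4. Positive frequencies are strictly smaller.** Put $f=\chi\zeta(Y-2w)$. Then
$$r^2(U_{rr}+iU_t)+2U=-f+r^2\mathcal E,\qquad\mathcal E=i\chi'\zeta w+\chi(2\zeta'w_r+\zeta''w).$$
Write $[\,\cdot\,]_{>K}$ for the norm $[\,\cdot\,]_+$ restricted to $\omega>K$, where $K\ge1$. Write $o_K(1)$ for a bounded quantity that tends to $0$ as $K\to\infty$, uniformly in $n$.

We have $[r^2\mathcal E]_{>K}=o_K(1)$. On $r<\eta<1$, the square of this norm is at most $\|\chi'w\|_2\|r^4\partial_t(\chi'w)\|_2\lesssim\eta$. On $\eta\le r\le2$, the function $\chi w$ is bounded in $H_t^{9/8}L_r^2\cap L_t^2H_r^2$, so $\mathcal E$ is bounded in $H_t^{9/16}L_r^2$. Lemma 5.1 therefore gives
$$\sqrt7\,[U]_{>K}\le[f]_{>K}+o_K(1). \tag{5.7}$$

Let $\tilde w=e^{-y|D|}w$ be the harmonic extension to $t+iy$, $y>0$. Put $\bar\partial=\frac12(\partial_t+i\partial_y)$ and $\partial=\frac12(\partial_t-i\partial_y)$. Then
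$$\bar\partial\tilde w=-iD_+e^{-y|D|}w,\qquad\partial\tilde w=iD_-e^{-y|D|}w .$$
The maximum principle gives $|\ell+\epsilon\tilde w|\le a\sqrt r$. We extend $f$, not harmonically, by
$$\tilde f=\chi\zeta\big(\epsilon^{-1}G(r,\ell+\epsilon\tilde w)-2\tilde w\big).$$
As in (3.4), $\|\tilde f(y)\|_{L^2_{t,r}}\lesssim1$ for $y\le1$. The $\bar\partial$ derivative of the bracket is $(N_z-2)\bar\partial\tilde w+N_{\bar z}\overline{\partial\tilde w}$. So (2.3) gives
$$|\bar\partial\tilde f|\le\gamma|\chi|\zeta\big(\vartheta|\bar\partial\tilde w|^2+(1-\vartheta)|\partial\tilde w|^2\big)^{1/2}+C|\chi'|\zeta(|\tilde w|+g). \tag{5.8}$$

Let $\delta=K^{-1/2}$. We have $\partial_y\big(e^{-\omega y}\hat{\tilde f}\big)=-2ie^{-\omega y}\widehat{\bar\partial\tilde f}$. Integrating over $0<y<\delta$ and applying Cauchy–Schwarz,
$$[f]_{>K}\le\sqrt2\,\|\bar\partial\tilde f\|_{L^2(y<\delta)}+C\sup_{\omega>K}\sqrt\omega\,e^{-\omega\delta}. \tag{5.9}$$

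The commutators $[\chi,D_\pm e^{-y|D|}]\zeta w$ are bounded in $L^2_{t,r}$, uniformly for $y\le1$. For the part of $w$ near $\operatorname{supp}\chi$, this holds because the symbols are $1$-Lipschitz. For the rest, use the kernel bound $O(t^{-2})$ and (3.3). So moving $\chi$ inside the extension in (5.8) costs $O(\delta^{1/2})$ in $L^2(y<\delta)$, as does the last term of (5.8).

Combining (5.7)–(5.9) and integrating in $y$, we obtain
$$\sqrt7\,[U]_{>K}\le\gamma\Big(\int\big(\vartheta1_{\omega>0}+(1-\vartheta)1_{\omega<0}\big)\big(1-e^{-2\delta|\omega|}\big)|\omega|\,\|\hat U\|_2^2\,d\omega\Big)^{1/2}+o_K(1). \tag{5.10}$$
Taking $K=1$ gives $\sqrt7[U]_+\le\gamma\max([U]_+,[U]_-)+C$. Together with (5.6), this shows that
$$[U]_++[U]_-\lesssim1. \tag{5.11}$$
The same bound holds for $U^0=\chi\zeta w^0$.

Passing to a subsequence, define the defects
$$d_\pm=\lim_{K\to\infty}\lim_{n\to\infty}\int_{\pm\omega>K}|\omega|\,\|\hat U_n\|_2^2\,d\omega .$$
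Then (5.10) gives $7d_+\le\gamma^2(\vartheta d_++(1-\vartheta)d_-)$. Hence
$$d_+\le(\gamma^2/7)\,d_-. \tag{5.12}$$

**Step 5. Time increments do not concentrate at $r=0$.** Let $z$ and $H$ be the increments of $w_n-w^0$ and $Y_n$ over a fixed time step $h$. Then $r^2(iz_t+z_{rr})=-H$ and
$$|H-2z|\le\gamma|z|+e,\qquad e=C|w^0(\cdot+h)-w^0| .$$
Let $Z=\chi\zeta_\delta z$ with $0<\delta<1/2$. By (5.11), the frequencies $|\omega|>K$ contribute $O(K^{-1/2})$ to $\|Z\|_2$. For $|\omega|\le K$, apply the case $\omega=0$ of Lemma 5.1 to $\hat Z$, treating $r^2\omega\hat Z$ as an error. The terms containing derivatives of $\zeta_\delta$ tend to zero as $n\to\infty$. Therefore
$$(\sqrt7-\gamma)\limsup_n\|Z\|_2\lesssim K^{-1/2}+K\delta^2+\|\chi\zeta_\delta e\|_2 .$$
The left side does not depend on $\delta$. Letting $\delta\to0$ and then $K\to\infty$ shows that it is zero.

Averaging in $h$, we conclude that for every $R$,
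$$w_n-w^0-s_n\to0\ \text{ in }L^2(B_R),\qquad s_n(r)=\int_0^1(w_n-w^0)\,dt. \tag{5.13}$$
The functions $s_n$ are bounded in $L^2(0,R)$ and tend to zero locally uniformly in $r>0$.

If $|\ell_n|^2=o(\epsilon_n)$, then $\|g\|_2\to0$. By (3.4), the same argument applies to $z=w_n-w^0$ itself. In that case $w_n\to w^0$ in $L^2(B_1)$.

**Step 6. Passage to the limit.** By (5.13) and the properties of $\beta$, we have $\mathcal L\to0$. So $\mathcal B[w_n]\to0$ by (5.3).

Next, $\mathcal R[w_n]\to\mathcal R[w^0]$. For its first term, use Lemma 3.1 and the tail bound. For the second, use (5.13) and $\int|D|\chi^2=0$. For the third, use (5.5).

By (5.13), $\int_{-K}^K\omega\|\hat U_n\|_2^2\,d\omega\to\int_{-K}^K\omega\|\hat U^0\|_2^2\,d\omega$. Here $s_n$ contributes nothing, because $s_n\rightharpoonup0$ and $|\hat\chi|$ is even. Formula (5.4) also holds for $w^0$. We obtain
$$0=\mathcal B[w^0]+2(d_--d_+).$$

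Since $w^0$ is free and $D_+w^0=0$, we have $\mathcal I[w^0]=\Gamma(w^0)-r\partial_r|w^0_r|^2$. Integrate the second term by parts. The function $r(1-\zeta_\delta)$ is nondecreasing, and $r|w_r^0|^2\lesssim r^{2p-2}$ at infinity. Hence
$$\mathcal B[w^0]\ge\iint\chi^2\Gamma(w^0)\ge0 .$$
With (5.12), this forces $d_\pm=0$, which is (a). It also forces $w^0$ to be independent of $t$. Then $w^0_{rr}=0$, so $w^0$ is constant by the growth bound. With Step 5, this gives (b). ∎

## 6. Proof of Theorem 4

For dyadic $R\ge1$, let $c_R$ be the mean of $\phi$ on $B_R$, and put $e(R)=R^{-1}\|\phi-c_R\|_{L^2(B_R)}$. Then
$$|c_{2R}-c_R|\lesssim R^{-1/2}e(2R). \tag{6.1}$$
By Lemma 4.1 we can fix $p\in(\frac12,1)$ with $e(R)=o(R^p)$.

**The function $e$ is bounded.** Suppose not, and let $e^*(R)=\max_{L\le R}e(L)$. Choose $R_n'\to\infty$ with $e(R_n')=e^*(R_n')$. Let $R_n$ maximize $e^*(R)/R^p$ over $R\ge R_n'$. Then
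$$e_n:=e(R_n)=e^*(R_n)\to\infty,\qquad e(KR_n)\le K^pe_n\quad(K\ge1).$$
By (6.1),
$$|c_{R_n}|\lesssim1+\sum_{L\le R_n}L^{-1/2}\min(e_n,L^p)\lesssim1+e_n^{1-1/(2p)}=o(e_n^{1/2}).$$
Write $\phi^{(R_n)}=\ell_n+\epsilon_nw_n$, with $\ell_n=R_n^{-1/2}c_{R_n}$ and $\epsilon_n=e_n/R_n\to0$. Then $|\ell_n|^2=o(\epsilon_n)$. Condition (3.3) holds by (6.1), since $p>1/2$. Each $w_n$ has mean zero and norm one in $L^2(B_1)$. This contradicts Proposition 5.2(b).

**The solution is stationary.** Since $e$ is bounded, (6.1) shows that $c_R$ has a limit $c$, and $\|\phi-c\|_{L^2(B_R)}\lesssim R$. Take any $R_n\to\infty$. Apply Proposition 5.2 to $\phi^{(R_n)}$, with $\ell_n=R_n^{-1/2}c$ and $\epsilon_n=(1+|c|^2)/R_n$. For fixed $h$ and $L$, and large $n$,
$$\|\phi(\cdot+h)-\phi\|_{L^2(B_L)}^2\lesssim R_n^2\|U_n(\cdot+hR_n^{-2})-U_n\|_2^2\lesssim|h|\int\min\Big(1,\frac{|\omega h|}{R_n^2}\Big)|\omega|\,\|\hat U_n\|_2^2\,d\omega .$$
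The right side tends to zero by Proposition 5.2(a). So $\phi$ is stationary. ∎

## 7. Proof of Theorems 1 and 3

Let $u$ be a bounded solution and $\phi=ru$. By Lemma 2.1, $S(-t)\phi(t)$ has a weak limit $\phi_+$ as $t\to T$. Put $\psi(t)=\phi(t)-S(t)\phi_+$.

For $f\in\mathcal H$ and $L>0$,
$$\|\partial_rS(t)f\|_{L^2(0,L\sqrt{\tau(t)})}\to0\qquad\text{as }t\to T. \tag{7.1}$$
If $T<\infty$ this follows from continuity. If $T=\infty$ it follows from the density of $\mathcal D$, which also gives $|S(t)f|_*\to0$.

For $t_n\to T$ and $\lambda_n>0$, put $\phi_n(s)=\phi(t_n+\lambda_n^2s)^{(\lambda_n)}$. A *limit solution* is a limit of such a sequence with $\lambda_n\ll\sqrt{\tau(t_n)}$. It is defined for all $s\in\mathbb R$.

The next lemma needs no amplitude bound. Part (b) uses the incoming/outgoing decomposition of Enss, as in [T].

**Lemma 7.1.**

(a) *Limit solutions are nonradiative. If $\lambda_n=L\sqrt{\tau(t_n)}$, then $\phi_n\to0$ locally uniformly. For each $\delta>0$, $\sup_{r\ge\delta\sqrt\tau}r^{-1/2}|\psi(t,r)|\to0$ as $t\to T$.*

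(b) $\limsup_{t\to T}\|\psi_r(t)\|_{L^2(r>L\sqrt\tau)}\le C/L$, *with $C$ independent of $L$.*

(c) $\liminf_{t\to T}\int_0^{L\sqrt\tau}(|\phi_r|^2-\bar\phi F)\,dr\le0$ *for every $L$.*

*Proof.* (a) For $\varphi\in\mathcal D$ and $s>0$, Lemma 2.1(c) gives
$$\big|\langle\phi_n(s),S(s)\varphi\rangle-\langle(S(t_n)\phi_+)^{(\lambda_n)},\varphi\rangle\big|\lesssim1/|s| .$$
For $s<0$ the same holds with $\phi(0)$ in place of $\phi_+$. The second pairing tends to zero by (7.1). So limit solutions are nonradiative.

Let $\lambda_n=L\sqrt{\tau(t_n)}$. Any limit of $\phi_n$ vanishes at $s=-L^{-2}$ if $T=\infty$, and at $s=L^{-2}$ if $T<\infty$. So it is zero by Lemma 2.1(b). With (7.1), this proves the last assertion for $r\sim\sqrt\tau$.

For $r\gg\sqrt\tau$, put $\psi_*=\psi(0)$ if $T=\infty$, and $\psi_*=0$ otherwise. Lemma 2.1(a), which also holds for free waves, gives
$$\|\psi(t)-\psi_*\|_2\lesssim\tau^{1/2},\qquad\|\psi(t)-\psi_*\|_\infty\lesssim\tau^{1/4}. \tag{7.2}$$
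Since $r^{-1/2}\psi_*(r)\to0$ at infinity, this completes (a).

(b) Let $\lambda_n=L\sqrt{\tau(t_n)}$ and $\psi_n=\psi(t_n)^{(\lambda_n)}$. Extend $\psi_n$, $\phi_n$ and $F_n$ oddly to $\mathbb R$. We test $\psi_n'$ against $\varphi_n\in C_c^\infty(1,\infty)$ with $\|\varphi_n\|_2=1$.

Write $1=\Pi_0+\Pi_++\Pi_-$, using smooth spatial Fourier multipliers supported in $|\xi|\le2$ and $\pm\xi\ge1$. By (7.2), $\|\Pi_0\psi_n'\|_2\le C/L+o(1)$.

Put $\Psi_\pm(s)=e^{is\partial_r^2}\Pi_\pm\varphi_n$, and let $\pm s\ge0$. By nonstationary phase, $\Psi_\pm(s)$ and its derivatives are $O(\langle s\rangle^{-3})$ on $|r|\le(1+|s|)/2$. Split $F_n$ using the cutoff $\zeta(4|r|/(1+|s|))$. By oddness and (2.2),
$$\Big|\frac d{ds}\langle\partial_r\phi_n(s),\Psi_\pm(s)\rangle\Big|\lesssim\langle s\rangle^{-3}\int_0^{1+|s|}r|F_n|\,dr+\sup_{r\ge(1+|s|)/4}r^{-2}|v_n|^\alpha .$$
The right side is $O(\langle s\rangle^{-2})$. By (a), it tends to zero for each $s$.

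Integrating forward to time $T$ gives $\langle\psi_n',\Pi_+\varphi_n\rangle\to0$. Integrating backward to time $0$ gives
$$\langle\psi_n',\Pi_-\varphi_n\rangle=\langle f_n,\Psi_-(-t_n/\lambda_n^2)\rangle+o(1),\qquad f_n=\partial_r\big(\psi(0)^{(\lambda_n)}\big).$$
If $T<\infty$, then $\lambda_n\to0$, so $\|\Pi_-f_n\|_2\to0$. If $T=\infty$, then $f_n$ concentrates in $L^2$ at the origin, where $\Psi_-$ is uniformly bounded. In both cases the pairing tends to zero.

(c) Let $\sigma$ be smooth and compactly supported, with $\sigma(r)=r$ near $0$. The localized virial identity is
$$\frac d{dt}\int\sigma\operatorname{Im}\bar\phi\phi_r=\int\Big(2\sigma'|\phi_r|^2-\tfrac12\sigma'''|\phi|^2-\big(\sigma'+\tfrac\sigma r\big)\bar\phi F+2\big(\tfrac\sigma r\big)'\mathcal N(v)\Big). \tag{7.3}$$
At $\dot H^1$ regularity, it is justified by replacing the multiplier $\sigma\partial_r+\sigma'/2$ with symmetric difference quotients of the unitary group it generates.

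Given $\eta>0$, choose $\sigma=r$ on $[0,2L]$ with $-\eta\le\sigma'\le1$. Take $\lambda_n=\sqrt{\tau(t_n)}$. Integrate (7.3) for $\phi_n$ over the unit interval on which $1\le\tau/\tau(t_n)\le2$. By (a), the left side tends to zero. So do all terms on $r\ge L$ that do not contain $\phi_r$. Hence the time average of the quantity in (c) is at most $C\eta+o(1)$. ∎

**Proposition 7.2.** *If every limit solution is stationary, then $u$ resolves.*

*Proof.* Let $t_n\to T$. If $|\psi(t_n)|_*$ does not tend to zero, rescale at a point where the supremum is attained. By Lemma 7.1(a), this scale is $o(\sqrt{\tau(t_n)})$. By (7.1), the weak limit is a nonzero stationary solution.

Subtract this bubble and repeat. Each new scale is asymptotically separated from the previous ones, and each step lowers the squared $\mathcal H$ norm by $\|q\|_{\mathcal H}^2$. So the process stops, with a remainder that tends to zero in $|\cdot|_*$.

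With $\lambda_{J+1}=\sqrt{\tau(t)}$, define
$$\mathsf d_J(t)=\inf_{\theta_j,\lambda_j}\Big(\Big|\psi(t)-\sum_{j\le J}e^{i\theta_j}q^{(1/\lambda_j)}\Big|_*+\sum_{j\le J}\frac{\lambda_j}{\lambda_{j+1}}\Big).$$
We have shown that $\min_{J\le J_0}\mathsf d_J(t)\to0$ for some $J_0$. Each $\mathsf d_J$ is continuous. When $\mathsf d_J$ is small, $\int(r^{-1/2}|\psi|-\frac12|q|_*)_+\,dr/r$ is close to $J$ times a fixed positive number. So two different $\mathsf d_J$ cannot be small at the same time. Hence $\mathsf d_J(t)\to0$ for a single $J$.

Choose corresponding parameters, and let $f(t)$ be the remainder. Then $|f(t)|_*\to0$, so $f(t)$ tends weakly to zero at every scale, and $\int|r^{-1/2}f|^{2+\alpha}dr/r\to0$. Since $S(-t)\psi(t)\rightharpoonup0$, the energy decouples:
$$E(\phi)=JE(q)+\lim_{t\to T}E(S(t)\phi_+)+\tfrac12\|f(t)\|_{\mathcal H}^2+o(1).$$
Thus $\|f(t)\|_{\mathcal H}$ has a limit.

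For the stationary solution $q$, the integral of $|\phi_r|^2-\bar\phi F$ vanishes. By (7.1), the integral in Lemma 7.1(c) is therefore $\int_0^{L\sqrt\tau}|f_r|^2dr+o(1)$. Parts (b) and (c) of that lemma show that the limit of $\|f(t)\|_{\mathcal H}$ is at most $C/L$, for every $L$. So it is zero. ∎

Limit solutions are nonradiative and satisfy $|v|\le\mathfrak a(u)$. If $\mathfrak a(u)^\alpha<V_\alpha$, or if the equation is (1.2), there is an admissible $a\ge\mathfrak a(u)$. Theorem 4 and Proposition 7.2 then show that $u$ resolves.

Conversely, if a solution of (1.1) resolves, then (7.1) gives $\mathfrak a(u)^\alpha\le(2+\alpha)/8<V_\alpha$. This proves Theorems 1 and 3. ∎

## 8. Proof of Theorem 2

Let $b=0$ and $K(\phi)=\int(|\phi_r|^2-\bar\phi F)\,dr$. Then $E=\frac13\|\phi\|_{\mathcal H}^2+\frac16K$. Besides local well-posedness, we use three known results.

- **[KM], [DM, Theorems 1 and 2].** A radial solution with $E(u)\le E(W)$ and $\|\nabla u(0)\|_2\le\|\nabla W\|_2$ is a ground state or scatters in at least one time direction.
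- **[NR, Section 3, the one-pass and variational propositions].** For each $\delta>0$ there are $\epsilon,\kappa>0$ with the following property. A maximal radial solution with $E<E(W)+\epsilon$ satisfies one of three conditions for all late times: it is within $\delta$ of the ground states in $\dot H^1$; or $K\ge0$; or $K\le-\kappa$.
- **Kato smoothing [KY].** If $iz_t+z_{rr}=f_1+f_2$ with the Dirichlet condition and zero initial data, then
$$\|z\|_{L^\infty L^2}+\|z/r\|_{L^2L^2}\lesssim\|rf_1\|_{L^2L^2}+\|f_2\|_{L^1L^2}.$$

**Lemma 8.1.** *A nonzero nonradiative solution with $\sup_t\|\phi(t)\|_{\mathcal H}\le\|q\|_{\mathcal H}$ is a ground state.*

*Proof.* Let $\mu\le\|q\|_{\mathcal H}$ be the infimum of $\sup_t\|\phi(t)\|_{\mathcal H}$ over nonzero nonradiative solutions. By Theorem 4, each such solution has $\sup|v|\ge|q|_*$. After scaling and time translation, a minimizing sequence therefore has a nonzero limit. So $\mu$ is attained. It suffices to show that every minimizer $\phi$ is a ground state.

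First, $v(t,r)\to0$ as $r\to0$, locally uniformly in $t$. Otherwise, rescaling at points $(t_n,r_n)\to(t_*,0)$ produces a nonzero nonradiative solution $\tilde\phi$ with
$$\sup_t\|\tilde\phi(t)\|_{\mathcal H}^2\le\mu^2-\|\phi(t_*)\|_{\mathcal H}^2<\mu^2 .$$

Let $z$ be the difference between $\phi$ and the strong solution with the same data. On compact time intervals, $|iz_t+z_{rr}|\le(\eta r^{-2}+C_\eta)|z|$ for every $\eta>0$. Kato smoothing gives $z=0$.

At a finite endpoint of the lifespan we would have $\mathfrak a=0$. Theorem 1 would then give strong convergence, and the solution could be continued. So $\phi$ is a global strong solution.

Here $\phi_+=0$, so Lemma 7.1(b) and (c) give $\liminf_{t\to\infty}K(\phi(t))\le0$. Hence $E(\phi)\le\frac13\|q\|_{\mathcal H}^2=E(q)$. A nonradiative solution that scatters tends to zero in $\mathcal H$, and then vanishes by conservation of energy. So $\phi$ is a ground state by [KM, DM]. ∎

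**Case 1.** For small $\eta$, every nonradiative solution with $\sup_t\|\phi\|_{\mathcal H}^2\le\|q\|_{\mathcal H}^2+\eta$ satisfies $|v|^4\le4/5$. Otherwise, normalize counterexamples so that $|v(0,1)|^4\ge4/5$ and let $\eta\to0$. The limit contradicts Lemma 8.1, since $|q|_*^4=3/4$.

As $4/5<36/43=V_4$, these solutions are stationary by Theorem 4. In Case 1 this applies to all limit solutions. So $u$ resolves by Proposition 7.2, and the energy bound forces $J\le1$.

**Case 2.** Apply [NR] with $\delta$ and $\epsilon$ small. Its first alternative falls under Case 1. So does the second, because $K\ge0$ gives $\|\phi\|_{\mathcal H}^2\le3E$.

For the third, take $\sigma$ and $\phi_n$ as in the proof of Lemma 7.1(c). Since $T=\infty$, Lemma 7.1(a) gives $\int_{r>\sqrt t}\bar\phi F\to0$. As $\sigma'\le1$, the right side of (7.3) is at most $2K+o(1)\le-2\kappa+o(1)$. But its integral over a unit time interval tends to zero. So the third alternative cannot occur. Decreasing $\eta$ completes the proof. ∎
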